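\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{T1}{Theorem~\ref{main-formula}}
\newtheorem*{T2}{Theorem~\ref{main-inverse-limit}}
\newtheorem*{T3}{Theorem~\ref{main-factors}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\CC}{\mathcal C}
\newcommand{\mdim}{\operatorname{mdim}}
\newcommand{\umdim}{\overline{\operatorname{mdim}}_{\mathrm M}}
\newcommand{\lmdim}{\underline{\operatorname{mdim}}_{\mathrm M}}
\newcommand{\hmdim}{\underline{\operatorname{mdim}}_{\mathrm H}}
\newcommand{\urdim}{\overline{\operatorname{rdim}}}
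\newcommand{\lrdim}{\underline{\operatorname{rdim}}}

\title[Minimal metric mean dimension without markers]{Minimal metric mean dimension and factor entropies of dynamical systems without markers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the least metric mean dimension of an arbitrary $\Z^k$-action on a compact metrizable space $X$. The minimum over compatible metrics is attained, is the same for the upper and lower versions, and equals a topological invariant $\dim_+(X)$, which is the dimension of $X$ as seen by its ergodic measures of positive entropy. For $k=1$ this gives a double variational principle for every homeomorphism. For actions of any countably infinite amenable group, we prove that $\dim_+(X)=0$ if and only if $X$ is an inverse limit of systems of finite entropy, and that in this case every number in $[h(Y),h(X)]$ is the entropy of a system lying between $X$ and a given factor $Y$. No marker property or freeness is assumed.
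\end{abstract}

\maketitle

\section{Introduction}

Let a countably infinite amenable group $G$ act on a compact metrizable space $X$. The \textit{topological entropy} $h(X)$ is obtained by counting the orbit segments that can be told apart at a scale $s$ and then letting $s$ tend to zero. When $h(X)$ is infinite, the rate of divergence is recorded by the \textit{metric mean dimension} of Lindenstrauss and Weiss \cite{LW} (Definition~\ref{def:mmdim}). Like box dimension, this quantity depends on the metric. The least box dimension of a compact space is its covering dimension, by the theorem of Pontrjagin and Schnirelmann, and a basic problem of mean dimension theory is to find the least metric mean dimension of a dynamical system.

Gromov's mean dimension $\mdim(X)$ is always a lower bound \cite{LW}. It is known to be the answer for $\Z$-systems with the \textit{marker property}, that is, those which have, for each $n$, an open set that meets every orbit and is disjoint from its first $n$ iterates.

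\begin{theorem}[\cite{L99,G17,LT}]\label{known}
Let $X$ be a $\Z$-system with the marker property. Then
\[
\mdim(X)=\min_\rho \lmdim(X,\rho)=\min_\rho\umdim(X,\rho).
\]
Moreover, $\mdim(X)=0$ if and only if $X$ is an inverse limit of systems of finite entropy.
\end{theorem}

Gutman, Lindenstrauss, and Tsukamoto \cite{GLT} extended the first equality and the last assertion to $\Z^k$-systems with markers, and conjectured that the last assertion holds for all actions of amenable groups. Lindenstrauss and Tsukamoto \cite{LT} used Theorem~\ref{known} to prove their \textit{double variational principle}, and posed the problem of removing the marker property. This hypothesis is a real restriction. It fails whenever there is a periodic point, and it can fail for free actions \cite{TTY}, even isometric ones \cite{DL}.

For general systems, Meyerovitch \cite{M26} has recently introduced a \textit{dynamical dimension}, defined by averaging the order of an open cover against all invariant measures. Gutman, Pessil, and Wang \cite{GPW} have given a double variational principle for it. It is not the least metric mean dimension, however, since it is infinite for the zero entropy example of \cite{DL} (see \cite{M26}). We show that the right invariant appears when the measures of zero entropy are ignored.

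Let $\M_+(X)$ be the set of ergodic measures of positive entropy. We define $\dim_+(X)$ to be the infimum of all $D\geq0$ such that every continuous map from $X$ to any $\R^d$ is a uniform limit of continuous maps $f=(f_1,\dots,f_d)$ with
\begin{equation}\label{eq:dimplus}
\sum_{i=1}^d\mu(f_i=0)\leq D\qquad\text{for all }\mu\in\M_+(X).
\end{equation}
With point masses in place of $\M_+(X)$, this is the classical description of covering dimension by unstable values. Our main result is the following.

\begin{T1}
Let $X$ be any $\Z^k$-system. Then
\[
\dim_+(X)=\min_\rho\lmdim(X,\rho)=\min_\rho\umdim(X,\rho),
\]
where $\rho$ ranges over the compatible metrics on $X$.
\end{T1}

It follows that the double variational principle holds for every $\Z$-system, with $\dim_+(X)$ as its value (Corollary~\ref{dvp}). The vanishing of the invariant can be characterized over every amenable group.

\begin{T2}
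Let $G$ be a countably infinite amenable group and let $X$ be a $G$-system. Then $\dim_+(X)=0$ if and only if $X$ is an inverse limit of systems of finite entropy.
\end{T2}

Hence a $\Z^k$-system is such an inverse limit exactly when it has zero metric mean dimension for some metric.

Theorem~\ref{known} grew out of the question of Shub and Weiss \cite{SW} whether entropy can always be lowered by passing to a factor. For $G=\Z$, Lindenstrauss found factors of all intermediate entropies when $X$ is finite-dimensional \cite{L95}, and later treated extensions of infinite minimal systems \cite{L99}. For amenable groups, McGoff and Pavlov \cite{MP} settled the zero-dimensional case. The next theorem covers, in particular, every action of finite entropy.

\begin{T3}
Let $G$ be a countably infinite amenable group, let $X$ be a $G$-system with $\dim_+(X)=0$, and let $\pi:X\to Y$ be a factor map. For each $a\in[h(Y),h(X)]$, the map $\pi$ is a composition of factor maps $X\to Z\to Y$ with $h(Z)=a$.
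\end{T3}

\begin{remark}
Theorem~\ref{metric} and \cite{LW} give $\mdim(X)\leq\dim_+(X)$. We make no claim that equality holds in general, so we do not prove the conjectures of \cite{GLT,LT} as they are phrased in terms of $\mdim$. Also, we prove the lower bound in Theorem~\ref{main-formula} only for $\Z^k$, whereas the upper bound holds for all amenable groups.
\end{remark}

Our strategy has parallels in the work of Bland, McGoff, and Pavlov \cite{BMP} on subsystems of shifts of finite type, which builds on that of Desai \cite{desai}. They lay a zero entropy tiling over the system, modify the system in many small steps, and control the entropy of each step by means of a thin \textit{frame}. We too proceed by steps, whose cost is read off from a boundary set for which we borrow their term, and Theorem~\ref{main-factors} is the counterpart for factors of their theorem. But a function on the product of $X$ with a tiling system does not descend to $X$, so our frames must be found in $X$ itself. Two observations make this possible. First, a frame need only be thin for the measures in $\M_+(X)$. Second, each such measure has a Bernoulli factor, whose randomness can be used to put the frame in general position.

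Several other ingredients are borrowed. The construction of functions from nested small boundaries goes back to \cite{SW,L95}; see also \cite{DGL}. The definition of $\dim_+$ is modelled on \cite{M26}, where dimension relative to a set of measures is studied. The union bound in \textsection4.2 is of the kind used in embedding theorems \cite{SYC}, and Lemma~\ref{shapiro} is the Golay--Rudin--Shapiro construction \cite{rudin}.

In \textsection2 we collect definitions and known facts. In \textsection3 we introduce frames and estimate the cost of refining one. We prove the results on metric mean dimension in \textsection4 and the results on factors in \textsection5. In \textsection6 we recall why Theorem~\ref{main-factors} needs a hypothesis.

\section{Basics of entropy and dimension}

\subsection{Systems and entropy}

From now on $G$ is a countably infinite amenable group with a F\o lner sequence $(F_n)_n$, so that $|KF_n\triangle F_n|/|F_n|\to0$ for every nonempty finite $K\subset G$. A $G$-\textit{system} is a nonempty compact metrizable space on which $G$ acts by homeomorphisms. Measures are Borel probability measures. The shift acts on $A^G$ by $(gw)_t=w_{tg}$. We write $\|\cdot\|$ for the supremum norm, taken over all points and coordinates, and we set
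\[
H(p)=-p\log p-(1-p)\log(1-p),\qquad \tau(t)=\max(-1,\min(t,1)).
\]

\begin{definition}[Generated factors]
Let $\Phi$ be a countable family of continuous real functions on $X$. The factor $X_\Phi$ \textit{generated} by $\Phi$ is the image of $X$ under $x\mapsto(f(gx))_{f\in\Phi,\,g\in G}$. We write $h(\Phi)=h(X_\Phi)$ and $h(f)=h(\{f\})$.
\end{definition}

Every factor arises in this way. We use the following standard facts (see \cite{KL}, and \cite{BMP} for the last).
\begin{enumerate}[(H1)]
\item $h(\Phi\cup\Psi)\leq h(\Phi)+h(\Psi)$, and $h(\Phi)$ is the supremum of $h(\Phi')$ over finite $\Phi'\subset\Phi$.
\item Let $c(E,s)$ be the least number of closed sup-norm balls of radius $s$ that cover $\{(f(gx))_{g\in E}:x\in X\}$. For any F\o lner sequence,
\[
h(f)=\sup_{s>0}\limsup_{n}|F_n|^{-1}\log c(F_n,s).
\]
\item $h(X)$ is the supremum of the entropies $h(\mu)$ of the ergodic measures on $X$. Every ergodic measure on a factor of $X$ lifts to an ergodic measure on $X$.
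\item The entropies of a descending sequence of subshifts over a finite alphabet converge to the entropy of their intersection.
\end{enumerate}

\subsection{Metric notions of dimension}

For a compatible metric $\rho$ on $X$ and a finite set $E\subset G$, let $\rho_E(x,y)=\max_{g\in E}\rho(gx,gy)$.

\begin{definition}[Metric mean dimension]\label{def:mmdim}
Let $\#(E,s)$ be the least number of sets of $\rho_E$-diameter at most $s$ that cover $X$, and let
\[
h(\rho,s)=\limsup_n|F_n|^{-1}\log\#(F_n,s).
\]
The upper and lower limits of $h(\rho,s)/\log(1/s)$ as $s\to0$ are denoted $\umdim(X,\rho)$ and $\lmdim(X,\rho)$.
\end{definition}

\begin{definition}[Lower mean Hausdorff dimension]\label{def:hausdorff}
For $G=\Z^k$, let $\hmdim(X,\rho)$ be the infimum of all $D>0$ with the following property. For every $s>0$ there are arbitrarily large cubes $Q=\{0,\dots,n-1\}^k$ for which $X$ has a countable cover by sets whose $\rho_Q$-diameters $r_j$ satisfy $r_j\leq s$ and $\sum_jr_j^{D|Q|}\leq1$.
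\end{definition}

The covers in Definition~\ref{def:mmdim} show that $\hmdim\leq\lmdim$. Requiring such covers for all large $n$ gives the mean Hausdorff dimension of \cite{LT}, which is therefore at least $\hmdim$.

\subsection{Bernoulli factors}

A measure of positive entropy need not be free, so we allow for a finite kernel.

\begin{definition}[Bernoulli families]
Let $\mu$ be an invariant measure, let $N$ be a finite normal subgroup of $G$, and let $0<p<1$. Functions $b^1,\dots,b^m\in L^2(\mu)$ form an $(N,p)$-\textit{Bernoulli family} if
\begin{enumerate}[i.]
\item each $b^l$ is $N$-invariant and is distributed as $(\xi-p)/\sqrt{p(1-p)}$, where $\xi$ is $\{0,1\}$-valued with mean $p$, and
\item the functions $b^l\circ g$ are independent, as $l$ ranges over $1,\dots,m$ and $g$ over representatives of the cosets of $N$.
\end{enumerate}
\end{definition}

\begin{prop}\label{sinai}
For every $\mu\in\M_+(X)$ and $m\geq1$ there is an $(N,p)$-Bernoulli family of size $m$, for some $N$ and some rational $p$.
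\end{prop}

\begin{proof}
In an ergodic action of positive entropy, almost every stabilizer $G_x$ is finite \cite{weiss,M16}. There are only countably many finite subgroups, so by ergodicity almost all stabilizers lie in one conjugacy class. Its members have equal positive probability, so the class is finite. By Dietzmann's lemma they generate a finite normal subgroup $N$.

For almost every $x$, the relation $gx\in Nx$ implies $g\in NG_x=N$. Thus $G/N$ acts freely and ergodically on $X/N$. This action has positive entropy, since the finite-to-one map $X\to X/N$ preserves entropy, and passing from $G$ to $G/N$ multiplies entropy by $|N|$. By Sinai's theorem for amenable groups \cite{OW}, a free ergodic action factors onto every Bernoulli shift of smaller entropy. Apply this with base $(1-p,p)^{\otimes m}$, where $p$ is a small rational number.
\end{proof}

\section{Frames}

\subsection{Definition and encoding}

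A continuous map into $\R^d$ is encoded by rounding its values to integers. The rounding is ambiguous only at half-integers.

\begin{definition}[Frames and names]
Let $f\in C(X,\R^d)$. The \textit{frame} of $f$ consists of the closed sets $\{f_i\in\Z+\frac12\}$, and its \textit{weight} is
\[
\kappa(f)=\sup_{\mu\in\M_+(X)}\sum_{i=1}^d\mu\big(f_i\in\Z+\tfrac12\big),
\]
where $\sup\varnothing=0$. A \textit{name} of $x\in X$ is a point $w\in(\Z^d)^G$ such that $|w_{g,i}-f_i(gx)|\leq\frac12$ for all $g$ and $i$. The names of all points form a subshift $\Sigma(f)$ over a finite alphabet, whose entropy we denote by $\hat h(f)$.
\end{definition}

\begin{lemma}\label{light-frame}
Let $D>\dim_+(X)$ and $f\in C(X,\R^d)$. There is $f'\in C(X,\R^d)$ with $\|f'-f\|<\frac14$ and $\kappa(f')\leq D$.
\end{lemma}

\begin{proof}
Let $t$ range over the half-integers with $|t|\leq\|f\|+1$. By the definition of $\dim_+$, there are continuous functions $u_{i,t}$ with $\|u_{i,t}-(f_i-t)\|<\frac14$ and $\sum_{i,t}\mu(u_{i,t}=0)\leq D$ for all $\mu\in\M_+(X)$. Let $\chi:\R\to[0,1]$ be continuous, equal to $1$ on $[-\frac14,\frac14]$, and zero outside $(-\frac12,\frac12)$. Put
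\[
f_i'=f_i+\sum_t\chi(f_i-t)\,(u_{i,t}-f_i+t).
\]
At each point at most one summand is nonzero, so $\|f'-f\|<\frac14$. If $f_i'(x)=t$, then $|f_i(x)-t|<\frac14$, and so $u_{i,t}(x)=f_i'(x)-t=0$.
\end{proof}

\subsection{Refining a frame}

For $0<r<\frac14$, let $\psi_r:\R\to\R$ be the continuous function that equals $n$ on $[n-\frac12+r,\,n+\frac12-r]$ for each $n\in\Z$ and is affine on the remaining intervals. We apply it to vectors coordinatewise. Replacing $f$ by $M\psi_r\circ f$ increases the resolution by a factor $M$, but produces new information only near the frame.

\begin{lemma}\label{refine}
Let $f\in C(X,\R^d)$ with $\kappa(f)\leq\kappa$, let $M\geq2$ be an integer, and let $\delta>0$. Suppose that $\sum_i\mu(f_i\in\Z+\frac12)\leq\beta$ for every invariant measure $\mu$. Then there is $r\in(0,\frac14)$ such that every continuous $f'$ with $\|f'-M\psi_r\circ f\|<\frac14$ has the following properties.
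\begin{enumerate}[i.]
\item $\|f'/M-f\|\leq1$.
\item If $n\in\Z$ and $|f_i(x)-n|<\frac14$, then $|f_i'(x)-Mn|<\frac14$.
\item $\hat h(f')\leq\delta+\max\big\{\hat h(f)+dH(\min(\kappa,\frac12))+\kappa\log M,\ \beta\log(M+1)\big\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two properties hold for every $r$, by the definition of $\psi_r$.

For $0\leq r<\frac14$, let $\ell_r(t)$ and $u_r(t)$ be the least and greatest integers at distance at most $\frac12+r$ from $t$. These functions are lower and upper semicontinuous, respectively. Hence
\[
J_r=\big\{(x,w)\in X\times(\Z^d)^G: M\ell_r(f_i(gx))\leq w_{g,i}\leq Mu_r(f_i(gx))\ \ \forall g,i\big\}
\]
is compact and invariant, and its projection $\Sigma_r$ to the second coordinate is a subshift.

For $r>0$ we have $\ell_r\leq\psi_r\leq u_r$. A name of $x$ with respect to $f'$ has integer entries within $\frac34$ of the numbers $M\psi_r(f_i(gx))$, so $\Sigma(f')\subset\Sigma_r$. As $r$ decreases to $0$ the sets $J_r$ decrease to $J_0$, and by compactness the $\Sigma_r$ decrease to $\Sigma_0$. Using (H4), fix $r>0$ with $h(\Sigma_r)\leq h(\Sigma_0)+\delta$.

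It remains to bound $h(\nu)$ for an ergodic measure $\nu$ on $\Sigma_0$. Lift $\nu$ to an ergodic measure $\lambda$ on $J_0$, and let $\mu$ be the marginal of $\lambda$ on $X$.

Suppose that $h(\mu)>0$. For $(x,w)\in J_0$ write $w=Ma+c$, where $a$ has integer entries and $c$ has entries in $\{0,\dots,M-1\}$. Then $a$ is a name of $x$ with respect to $f$, and $c_{g,i}=0$ unless $f_i(gx)\in\Z+\frac12$. Since $\mu\in\M_+(X)$, the probabilities $p_i=\lambda(c_{g,i}\neq0)$ have sum at most $\kappa$. Therefore
\[
h(\nu)\leq\hat h(f)+\sum_i\big(H(p_i)+p_i\log M\big)\leq\hat h(f)+dH(\min(\kappa,\tfrac12))+\kappa\log M.
\]

Suppose instead that $h(\mu)=0$. Let $\mathcal P$ be the finite partition of $X$ by the values of all $\ell_0\circ f_i$ and $u_0\circ f_i$. Given the atom containing $gx$, the entry $w_{g,i}$ has $M+1$ possible values if $f_i(gx)\in\Z+\frac12$, and one otherwise. Thus $h(\nu)\leq h(\mu,\mathcal P)+\beta\log(M+1)=\beta\log(M+1)$. The third property now follows from (H3).
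\end{proof}

\subsection{Classes of measures}

To bound $\dim_+(X)$ from above, we shall cover $\M_+(X)$ by countably many classes and treat each separately.

\begin{definition}[Thin maps]
Let $\CC$ be a set of measures on $X$. A map $f\in C(X,\R^d)$ is $(\CC,D)$-\textit{thin} if there is $t>0$ such that $\sum_i\mu(|f_i|\leq t)\leq D$ for all $\mu\in\CC$.
\end{definition}

\begin{lemma}\label{baire}
Suppose that $\M_+(X)$ is covered by countably many sets $\CC$, and that for each of them the $(\CC,D)$-thin maps are dense in $C(X,\R^d)$. Then the maps satisfying \eqref{eq:dimplus} are dense in $C(X,\R^d)$.
\end{lemma}

\begin{proof}
Thinness is an open condition, so Baire's theorem applies.
\end{proof}

\section{Results for metric mean dimension}

\subsection{Construction of a metric}

\begin{theorem}\label{metric}
Let $G$ be a countably infinite amenable group. Every $G$-system $X$ has a compatible metric $\rho$ with $\umdim(X,\rho)\leq\dim_+(X)$.
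\end{theorem}

The proof refines a frame infinitely often, adding new coordinates along the way. They are added so slowly that the term $\kappa\log M$ in Lemma~\ref{refine} is the only one that matters in the limit.

\begin{proof}
We may assume that $D=\dim_+(X)$ is finite. Choose continuous functions $v_1,v_2,\ldots:X\to[0,1]$ such that for any $x\neq y$ there is $i$ with $v_i(x)=0$ and $v_i(y)=1$. For $j\geq1$ put
\[
d_j=\lfloor\sqrt j\rfloor,\qquad M_j=2^j,\qquad P_j=M_1\cdots M_{j-1}=2^{j(j-1)/2}.
\]

We construct $f^j\in C(X,\R^{d_j})$ with $\kappa(f^j)\leq D+1/j$. Lemma~\ref{light-frame} gives $f^1$ with $\|f^1-v_1\|<\frac14$. Given $f^j$, take $r$ from Lemma~\ref{refine} with $M=M_j$, $\delta=1$, and $\beta=d_j$. Form $M_j\psi_r\circ f^j$, and append $v_{d_{j+1}}$ as a last coordinate if $d_{j+1}>d_j$. Applying Lemma~\ref{light-frame} to this map gives $f^{j+1}$.

The names of an appended coordinate use only the symbols $0$ and $1$, so that coordinate adds at most $\log2$ to the entropy. Hence
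\[
\hat h(f^{j+1})\leq2+\max\big\{\hat h(f^j)+(\sqrt j+Dj+1)\log2,\ (j+1)^{3/2}\log2\big\}.
\]
By induction,
\begin{equation}\label{eq:growth}
\hat h(f^j)\leq j^{3/2}\log2+\sum_{l<j}\big(2+(\sqrt l+Dl+1)\log2\big)=D\log P_j+O(j^{3/2}).
\end{equation}

The coordinate $f_i^j$ is defined for $j\geq i^2$. By part (i) of Lemma~\ref{refine}, the functions $f_i^j/P_j$ converge uniformly to a continuous function $f_i$, and
\[
\|f_i-f_i^j/P_j\|\leq2/P_j\quad(j\geq i^2),\qquad\|f_i\|\leq4/P_{i^2}.
\]
By part (ii), $f_i=0$ where $v_i=0$, and $f_i=1/P_{i^2}$ where $v_i=1$. Therefore
\[
\rho(x,y)=\sup_i|f_i(x)-f_i(y)|
\]
is a continuous metric on $X$, and it is compatible by compactness.

Suppose that $x$ and $y$ have names with respect to $f^j$ that agree at $g$. Then $|f_i(gx)-f_i(gy)|$ is at most $5/P_j$ for $i\leq d_j$, and at most $8/P_j$ for $i>d_j$. Thus $h(\rho,8/P_j)\leq\hat h(f^j)$. For large $j$ and $8/P_{j+1}\leq s\leq8/P_j$, we obtain
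\[
\frac{h(\rho,s)}{\log(1/s)}\leq\frac{\hat h(f^{j+1})}{\log(P_j/8)}.
\]
Since $\log P_j\sim\frac12j^2\log2$, the right side is at most $D+o(1)$ by \eqref{eq:growth}.
\end{proof}

\subsection{A general position theorem}

\begin{theorem}\label{position}
Let $X$ be a $\Z^k$-system and let $\rho$ be a compatible metric. Then $\dim_+(X)\leq\hmdim(X,\rho)$.
\end{theorem}

Here is the plan. We perturb a given map by a random linear combination of translates of functions that approximate a Bernoulli family. On a typical orbit segment, the values of the perturbation form a Gaussian vector of almost full rank, so each zero is an event of small probability. A union bound over a Hausdorff cover then limits the number of zeros on all typical segments at once. For this we need a Lipschitz bound on the perturbation that does not depend on the length of the segment, and we obtain it by conditioning.

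\begin{proof}
Fix $D>\hmdim(X,\rho)$, $\alpha\in(0,1)$, and $d\geq1$. It suffices to show that the maps satisfying \eqref{eq:dimplus} with $D+5\alpha$ in place of $D$ are dense in $C(X,\R^d)$. Choose $\eta$, $\gamma\in(0,1)$ and an integer $m$ with
\[
\eta=\frac{\alpha}{18d},\qquad(1-\gamma)^{-k}\leq\min\Big(2,\,1+\frac\alpha D\Big),\qquad m\geq\frac2{\gamma^k\eta^2}.
\]

Fix a countable dense subset of $C(X)$ consisting of $\rho$-Lipschitz functions. To each $m$-tuple $\varphi^1,\dots,\varphi^m$ from this set and each rational $p\in(0,1)$ we associate a class $\CC$. It consists of the invariant measures $\mu$ that have a $(\{0\},p)$-Bernoulli family with $\|\varphi^l-b^l\|_{L^2(\mu)}\leq\eta$ for all $l$. As $\Z^k$ is torsion-free, these classes cover $\M_+(X)$ by Proposition~\ref{sinai}.

Fix a class $\CC$, a Lipschitz map $f:X\to\R^d$, and $\varepsilon>0$. By Lemma~\ref{baire}, it is enough to find a $(\CC,D+5\alpha)$-thin map within $\varepsilon$ of $f$. Let $\Lambda\geq1$ bound all $\|\varphi^l\|$ and the Lipschitz constants of all $\varphi^l$ and $f_i$. Put
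\[
K=2\sqrt m\,\Lambda,\qquad L=K\sqrt{d/\alpha},\qquad K'=K+L\Lambda/\varepsilon,
\]
and choose $0<s<1/(4K')$ such that
\begin{equation}\label{eq:s}
(2\sqrt e)^d\,(4K')^{D+2\alpha}\,s^\alpha<2^{-4md}.
\end{equation}

Take a cube $Q$ of side $n$ and a cover $(S_j)_j$ with diameters $r_j\leq s$ as in Definition~\ref{def:hausdorff}. Let
\[
W=\{0,\dots,\lceil\gamma n\rceil-1\}^k,\qquad E=\{0,\dots,n-\lceil\gamma n\rceil\}^k.
\]
Then $E+W=Q$, and
\[
|W|\geq\gamma^k|E|,\qquad|Q|\leq2|E|,\qquad D|Q|\leq(D+\alpha)|E|.
\]
We take $n$ so large that $|E|$ exceeds the fourth moment of $b^l$, which depends only on $p$. In the rest of the proof, $|v|$ is the Euclidean norm of a vector $v$.

\smallskip
\textit{Step 1: most points are regular.} Let $A(x)$ be the matrix with rows indexed by $g\in E$, columns indexed by $(l,w)\in\{1,\dots,m\}\times W$, and entries $\varphi^l((g+w)x)/\sqrt{m|W|}$. Call $x$ \textit{regular} if $\R^E$ has a subspace $V(x)$ of codimension at most $18\eta|E|$ on which $|A(x)^Tv|\geq|v|/4$. The regular points form a closed set. We claim that
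\begin{equation}\label{eq:regular}
\mu(\{x:x\text{ is regular}\})\geq1-2\eta\qquad\text{for all }\mu\in\CC.
\end{equation}

Define $B(x)$ like $A(x)$, with $b^l$ in place of $\varphi^l$. For distinct $g,g'\in E$, the unordered pairs $\{g+w,g'+w\}$ are distinct for distinct $w$. So the products $b^l((g+w)x)\,b^l((g'+w)x)$, indexed by $(l,w)$, are orthonormal in $L^2(\mu)$. Each off-diagonal entry of $BB^T$ therefore has second moment $1/(m|W|)$. Each diagonal entry has mean $1$ and variance at most $|E|/(m|W|)$. In the Hilbert--Schmidt norm we get
\[
\int\|BB^T-I\|_{\mathrm{HS}}^2\,d\mu\leq\frac{2|E|^2}{m|W|}\leq\eta^2|E|,\qquad\int\|A-B\|_{\mathrm{HS}}^2\,d\mu\leq\eta^2|E|.
\]
Outside a set of measure $2\eta$, both integrands are at most $\eta|E|$. At such a point, $BB^T$ has at most $2\eta|E|$ eigenvalues below $\frac14$, and $(A-B)(A-B)^T$ has at most $16\eta|E|$ eigenvalues above $\frac1{16}$. If $v$ is orthogonal to all the corresponding eigenvectors, then $|A^Tv|\geq|v|/2-|v|/4$. This proves \eqref{eq:regular}.

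\smallskip
\textit{Step 2: the random perturbation.} Let $a_1,\dots,a_d$ be independent standard Gaussian vectors indexed by the pairs $(l,w)$, and put
\[
\theta_i(x)=\frac1{\sqrt{m|W|}}\sum_{l,w}a_{i,l,w}\,\varphi^l(wx).
\]
Then $(\theta_i(gx))_{g\in E}=A(x)a_i$.

Let $\Omega$ be the event that, for all $i$ and $l$ and all characters $\chi$ of $(\Z/n\Z)^k$, the real and imaginary parts of $\sum_wa_{i,l,w}\chi(w)$ have modulus at most $\sqrt{|W|}$. These are $2md|Q|$ conditions on centered, jointly Gaussian variables of variance at most $|W|$, and each holds with probability at least $\frac12$. \v Sid\'ak's inequality \cite{sidak} states that $\mathbb P(|\xi_j|\leq c_j\ \forall j)\geq\prod_j\mathbb P(|\xi_j|\leq c_j)$ for any centered Gaussian vector $(\xi_j)_j$. Hence
\begin{equation}\label{eq:omega}
\mathbb P(\Omega)\geq2^{-4md|E|}.
\end{equation}

On $\Omega$, Plancherel's theorem on $(\Z/n\Z)^k$ shows that the map $\R^Q\to\R^E$ given by $z\mapsto(\sum_wa_{i,l,w}z_{g+w})_{g\in E}$ has norm at most $\sqrt{2|W|}$. Summing over $l$ and using $|Q|\leq2|E|$, we find that on $\Omega$, for all $x,y\in X$,
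\begin{equation}\label{eq:lipschitz}
|A(x)a_i|\leq K\sqrt{|E|},\qquad|A(x)a_i-A(y)a_i|\leq K\rho_Q(x,y)\sqrt{|E|}.
\end{equation}

\smallskip
\textit{Step 3: the union bound.} Call $x$ \textit{bad} if it is regular and
\begin{equation}\label{eq:zero}
\theta_i(gx)+(L/\varepsilon)f_i(gx)=0
\end{equation}
for at least $(D+3\alpha)|E|$ pairs $(i,g)$ with $g\in E$. We show that for some outcome in $\Omega$ there is no bad point.

In each $S_j$ that contains a regular point, fix a regular point $x_j$ that does not depend on the outcome. Suppose that $\Omega$ occurs and that $S_j$ contains a bad point $x$. Let $E_i$ be the set of $g\in E$ satisfying \eqref{eq:zero}. By \eqref{eq:lipschitz},
\begin{equation}\label{eq:ball}
\Big|\big(\theta_i(gx_j)+(L/\varepsilon)f_i(gx_j)\big)_{g\in E_i}\Big|\leq K'r_j\sqrt{|E|}\qquad\text{for each }i.
\end{equation}

We estimate the probability of \eqref{eq:ball} for fixed sets $E_i$ with $\sum_i|E_i|\geq(D+3\alpha)|E|$. Let $q_i$ be the dimension of $V_i=\R^{E_i}\cap V(x_j)$. By the choice of $\eta$ we have $\sum_iq_i\geq(D+2\alpha)|E|$. The orthogonal projection of $A(x_j)a_i$ to $V_i$ is Gaussian with covariance at least $I/16$, so its density is at most $(4/\sqrt{2\pi})^{q_i}$. Condition \eqref{eq:ball} confines this projection to a fixed ball of radius $K'r_j\sqrt{|E|}$.

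A ball of radius $t\sqrt{|E|}$ in $\R^q$ has volume at most $e^{|E|/2}(\sqrt{2\pi}\,t)^q$, as one sees by integrating $e^{-|z|^2/2t^2}$. Since the $a_i$ are independent and $4K'r_j<1$, the probability of \eqref{eq:ball} is at most
\[
e^{d|E|/2}(4K'r_j)^{(D+2\alpha)|E|}\leq\big(e^{d/2}(4K')^{D+2\alpha}s^\alpha\big)^{|E|}\,r_j^{D|Q|}.
\]
Now sum over $j$ and over the at most $2^{d|E|}$ choices of $(E_i)_i$. By \eqref{eq:s}, the total is less than $2^{-4md|E|}$. By \eqref{eq:omega}, some outcome in $\Omega$ has no bad point. We fix such an outcome.

\smallskip
\textit{Step 4: conclusion.} Let $f_i'=f_i+\varepsilon\,\tau(\theta_i/L)$, so that $\|f'-f\|\leq\varepsilon$. If $f_i'(gx)=0$, then either \eqref{eq:zero} holds or $|\theta_i(gx)|>L$. By \eqref{eq:lipschitz}, the latter happens for at most $dK^2|E|/L^2=\alpha|E|$ pairs $(i,g)$. So for regular $x$, at most $(D+4\alpha)|E|$ pairs satisfy $f_i'(gx)=0$.

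The regular points form a compact set, so for some $t>0$ the same bound holds for the pairs with $|f_i'(gx)|\leq t$. Integrating this count and using \eqref{eq:regular}, we obtain
\[
\sum_i\mu(|f_i'|\leq t)\leq D+4\alpha+2\eta d\leq D+5\alpha
\]
for all $\mu\in\CC$. Thus $f'$ is $(\CC,D+5\alpha)$-thin.
\end{proof}

\subsection{The minimum over metrics}

\begin{theorem}\label{main-formula}
Let $X$ be any $\Z^k$-system. Then
\[
\dim_+(X)=\min_\rho\lmdim(X,\rho)=\min_\rho\umdim(X,\rho),
\]
where $\rho$ ranges over the compatible metrics on $X$.
\end{theorem}

\begin{proof}
By Theorem~\ref{position}, every $\rho$ satisfies
\[
\dim_+(X)\leq\hmdim(X,\rho)\leq\lmdim(X,\rho)\leq\umdim(X,\rho).
\]
For the metric of Theorem~\ref{metric}, all of these are equalities.
\end{proof}

For an invariant measure $\mu$ on a $\Z$-system, let $\urdim(\rho,\mu)$ and $\lrdim(\rho,\mu)$ be the upper and lower \textit{rate distortion dimensions} of \cite{LT}. They are the upper and lower limits of $R(\rho,\mu,s)/\log(1/s)$ as $s\to0$, where $R$ is the rate distortion function, and they are monotone in $\rho$.

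\begin{corollary}\label{dvp}
For every $\Z$-system $X$,
\[
\dim_+(X)=\min_\rho\sup_\mu\lrdim(\rho,\mu)=\min_\rho\sup_\mu\urdim(\rho,\mu),
\]
where $\mu$ ranges over the invariant measures.
\end{corollary}

\begin{proof}
We use two results from \cite[\textsection3]{LT}, neither of which assumes markers. First, $\urdim(\rho,\mu)\leq\umdim(X,\rho)$. Second, for every compatible $\rho$ there is a compatible $\rho'\leq\rho$ (one with tame growth of covering numbers) whose mean Hausdorff dimension is at most $\sup_\mu\lrdim(\rho',\mu)$. The second result and Theorem~\ref{position} give $\dim_+(X)\leq\sup_\mu\lrdim(\rho,\mu)$ for every $\rho$. The first gives $\sup_\mu\urdim(\rho,\mu)\leq\dim_+(X)$ for the metric of Theorem~\ref{metric}.
\end{proof}

\section{Results for factors}

In this section $G$ is again any countably infinite amenable group. We say that a continuous function \textit{separates} closed sets $C_0$ and $C_1$ if it equals $0$ on $C_0$ and $1$ on $C_1$.

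\subsection{Separating functions of small entropy}

\begin{prop}\label{urysohn}
Suppose that $\dim_+(X)=0$. Let $C_0$ and $C_1$ be disjoint closed sets, let $\delta>0$, and let $\beta\leq1$ be such that $\mu(X\setminus C_0)\leq\beta$ for all invariant $\mu$. Then $C_0$ and $C_1$ are separated by a function $f$ with
\[
h(f)\leq\max\big\{H(\min(\beta,\tfrac12)),\ \beta\log3\big\}+\delta\leq\log3+\delta.
\]
\end{prop}

\begin{proof}
Choose $\delta_j\in(0,\frac12)$ with $\sum_{j\geq0}(2\delta_j+H(\delta_j))\leq\delta$. Apply Lemma~\ref{light-frame} to a separating function with values in $[0,1]$, obtaining $f^0$ with $\kappa(f^0)\leq\delta_0$. Names with respect to $f^0$ use only the symbols $0$ and $1$, and the symbol $1$ can occur at $g$ only if $gx\notin C_0$. Every ergodic measure on $\Sigma(f^0)$ lifts to the system of pairs consisting of a point and one of its names. It therefore gives the symbol $1$ probability at most $\beta$, and so $\hat h(f^0)\leq H(\min(\beta,\frac12))$.

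Suppose that $f^j$ satisfies $\kappa(f^j)\leq\delta_j$, that $|f^j|<\frac14$ on $C_0$, and that $|f^j-2^j|<\frac14$ on $C_1$. Its frame misses $C_0$, so Lemma~\ref{refine} applies with $M=2$, error $\delta_j$, and the given $\beta$. Together with Lemma~\ref{light-frame}, it gives $f^{j+1}$ with the corresponding three properties and
\[
\hat h(f^{j+1})\leq\max\{\hat h(f^j),\ \beta\log3\}+2\delta_j+H(\delta_j).
\]
Thus every $\hat h(f^j)$ obeys the bound in the statement.

The functions $2^{-j}f^j$ converge uniformly to a function $f$ that separates $C_0$ and $C_1$, and $\|f-2^{-j}f^j\|\leq2\cdot2^{-j}$. If $w$ is a name of $x$ with respect to $f^j$, then $|f(gx)-2^{-j}w_g|\leq3\cdot2^{-j}$ for all $g$. By (H2), $h(f)\leq\sup_j\hat h(f^j)$.
\end{proof}

\subsection{Inverse limits of systems of finite entropy}

The proof of Theorem~\ref{position} used sets $E$, $W$, and $E+W$ of comparable sizes, which a general amenable group does not provide. Under an entropy bound we can instead fix the coefficients of the perturbation and draw all the randomness from the measure.

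\begin{lemma}\label{shapiro}
Let $E\subset G$ be finite and let $j\geq0$. There are a set $W\subset G$ with $|W|=2^j$ and signs $(a_w)_{w\in W}$ such that the sets $wE$, $w\in W$, are pairwise disjoint, and the operator
\[
R_j\xi=2^{-j/2}\sum_{w\in W}a_w\,\xi\circ w
\]
has norm at most $\sqrt2$ on $L^2(\mu)$ for every invariant measure $\mu$.
\end{lemma}

\begin{proof}
Write $U_t\xi=\xi\circ t$, so that $U_t$ is unitary and $U_wU_t=U_{tw}$. Start with $W_0=\{1_G\}$ and $S_0=T_0=I$. Suppose that $S_j$ and $T_j$ are signed sums of the $U_w$ with $w\in W_j$. Since $G$ is infinite, there is $t$ with $tW_jE\cap W_jE=\varnothing$ and $tW_j\cap W_j=\varnothing$. Put
\[
W_{j+1}=W_j\sqcup tW_j,\qquad S_{j+1}=S_j+T_jU_t,\qquad T_{j+1}=S_j-T_jU_t.
\]
By induction $S_jS_j^*+T_jT_j^*=2^{j+1}I$. Take $R_j=2^{-j/2}S_j$.
\end{proof}

\begin{prop}\label{bounded}
Suppose that there is $c<\infty$ such that any two disjoint closed subsets of $X$ are separated by a function $f$ with $h(f)\leq c$. Then $\dim_+(X)=0$.
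\end{prop}

\begin{proof}
Fix $\alpha\in(0,1)$. For each finite normal subgroup $N$, choose $s=s(N)\in(0,\frac16)$ with
\[
2e^{c+1}(6s)^{\alpha/|N|}<\alpha.
\]
For each such $N$, each rational $p\in(0,1)$, and each $\varphi$ in a countable dense subset of $C(X)$, let $\CC$ be the class of invariant measures $\mu$ that have an $(N,p)$-Bernoulli function $b$ with $\|\varphi-b\|_{L^2(\mu)}\leq s\sqrt\alpha$. These classes cover $\M_+(X)$ by Proposition~\ref{sinai}. We show that the $(\CC,3\alpha)$-thin functions are dense in $C(X)$. As $\alpha$ is arbitrary, the result then follows from Lemma~\ref{baire}, applied to each coordinate of a map into $\R^d$.

Let $v\in C(X)$ and $\varepsilon>0$. After an affine change of a separating function, we have $f$ with $h(f)\leq c$ that equals $-1$ on $\{v\leq-\varepsilon\}$ and $2$ on $\{v\geq\varepsilon\}$. The sets $NF_n$ form a F\o lner sequence. By (H2), for $E=NF_n$ with $n$ large, there is a set $\mathcal Y\subset\R^E$ with $|\mathcal Y|\leq e^{(c+1)|E|}$ such that every vector $(f(gx))_{g\in E}$ lies within $s$ of $\mathcal Y$ in the supremum norm.

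Let $\mathcal B$ be the closed set of all $z\in[0,1]^E$ for which some $y\in\mathcal Y$ satisfies $|z_g-y_g|\leq3s$ for at least $\alpha|E|$ elements $g$. Let $\lambda$ be the law of a random vector that is constant on each coset of $N$ in $E$, with independent uniform values in $[0,1]$ on distinct cosets. A union bound gives
\[
\lambda(\mathcal B)\leq e^{(c+1)|E|}\,2^{|E|}\,(6s)^{\alpha|E|/|N|}<\alpha.
\]

Let $\Gamma$ be the standard normal distribution function, and take $R_j$ from Lemma~\ref{shapiro}. For $\mu\in\CC$, consider the random vector $(R_jb(gx))_{g\in E}$. It is constant on cosets of $N$, because $N$ is normal. Its values on distinct cosets are independent, because the sets $wE$ are disjoint unions of cosets. Each value is a normalized signed sum of $2^j$ independent copies of $b$.

Consequently the law of $(\Gamma(R_jb(gx)))_{g\in E}$ is the same for all $\mu\in\CC$, and by the central limit theorem it converges weakly to $\lambda$. Since $\mathcal B$ is closed, we may fix $j$ for which this law gives $\mathcal B$ probability less than $\alpha$.

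Let $X'=\{|f-\Gamma\circ R_jb|\leq2s\}$. If $gx\in X'$ for at least $\alpha|E|$ elements $g\in E$, then $(\Gamma(R_jb(gx)))_{g\in E}\in\mathcal B$. By invariance it follows that $\mu(X')\leq2\alpha$. Moreover, $\Gamma$ has Lipschitz constant $1/\sqrt{2\pi}$, so
\[
\|\Gamma\circ R_j\varphi-\Gamma\circ R_jb\|_{L^2(\mu)}\leq\|\varphi-b\|_{L^2(\mu)}\leq s\sqrt\alpha.
\]
By Chebyshev's inequality, the continuous function $u=f-\Gamma\circ R_j\varphi$ satisfies $\mu(|u|\leq s)\leq3\alpha$ for all $\mu\in\CC$.

Finally, put $v'=v-\varepsilon\tau(v/\varepsilon)+\varepsilon\tau(u)$, so that $\|v'-v\|\leq2\varepsilon$. We have $u\leq-1$ on $\{v\leq-\varepsilon\}$ and $u\geq1$ on $\{v\geq\varepsilon\}$. Hence $v'=v$ where $|v|\geq\varepsilon$, and $v'=\varepsilon\tau(u)$ elsewhere. Thus $\{|v'|\leq\varepsilon s\}\subset\{|u|\leq s\}$, and $v'$ is $(\CC,3\alpha)$-thin.
\end{proof}

\begin{theorem}\label{main-inverse-limit}
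Let $G$ be a countably infinite amenable group and let $X$ be a $G$-system. Then $\dim_+(X)=0$ if and only if $X$ is an inverse limit of systems of finite entropy.
\end{theorem}

\begin{proof}
If $\dim_+(X)=0$, then Proposition~\ref{urysohn} gives functions $f_1,f_2,\dots$ of finite entropy that separate the points of $X$. So $X$ is the inverse limit of the factors $X_{\{f_1,\dots,f_n\}}$, which have finite entropy by (H1).

Conversely, let $X=\varprojlim X_n$ with $h(X_n)<\infty$. Proposition~\ref{bounded} with $c=h(X_n)$ shows that $\dim_+(X_n)=0$. By compactness, two disjoint closed subsets of $X$ have disjoint images in some $X_n$. By Proposition~\ref{urysohn}, these images are separated by a function of entropy at most $2$. Pulling it back to $X$, we see that Proposition~\ref{bounded} applies to $X$ with $c=2$.
\end{proof}

Combining this with Theorem~\ref{main-formula} gives the following.

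\begin{corollary}
A $\Z^k$-system $X$ is an inverse limit of systems of finite entropy if and only if $\lmdim(X,\rho)=0$ for some compatible metric $\rho$.
\end{corollary}

\subsection{Entropies of intermediate factors}

\begin{theorem}\label{main-factors}
Let $G$ be a countably infinite amenable group, let $X$ be a $G$-system with $\dim_+(X)=0$, and let $\pi:X\to Y$ be a factor map. For each $a\in[h(Y),h(X)]$, the map $\pi$ is a composition of factor maps $X\to Z\to Y$ with $h(Z)=a$.
\end{theorem}

\begin{proof}
We may assume that $a<h(X)$. Let $\varepsilon>0$, and choose $n\geq2$ so that $H(1/n)$ and $(\log3)/n$ are less than $\varepsilon$. Let $P$ be the closed invariant set of points whose orbit has fewer than $n$ elements. An ergodic measure on $P$ lives on one finite orbit, so $\mu(P)=0$ for all $\mu\in\M_+(X)$.

Each $x\notin P$ has arbitrarily small neighborhoods with $n$ disjoint translates, and these have measure at most $1/n$ for every invariant measure. Apply Proposition~\ref{urysohn} with $\beta=1/n$ to pairs of sets taken from a countable base. We obtain a family $\Phi=\{f_1,f_2,\dots\}$ with $h(f_j)<\varepsilon$ for all $j$, which distinguishes each $x\notin P$ from every other point of $X$. The map $X\to X_\Phi$ is then an isomorphism for each $\mu\in\M_+(X)$, and $h(\Phi)=h(X)$ by (H3).

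Let $\Psi$ be any countable family with $h(\Psi)\leq a$. By (H1), the numbers $h(\Psi\cup\{f_1,\dots,f_j\})$ increase from $h(\Psi)$ towards $h(X)$ in steps smaller than $\varepsilon$. One of them therefore lies in $(a-\varepsilon,a]$.

Start from a family $\Psi_0$ that generates $Y$, and apply this with $\varepsilon=1,\frac12,\frac13,\dots$ in turn. We get $\Psi_0\subset\Psi_1\subset\cdots$ with $a-1/i<h(\Psi_i)\leq a$ for $i\geq1$. By (H1), the union of these families generates a factor $Z$ of entropy $a$, and $\pi$ factors through $Z$.
\end{proof}

\section{A counter-example}

The hypothesis $\dim_+(X)=0$ cannot be omitted from Theorem~\ref{main-factors}. The example below is due to Lindenstrauss for $G=\Z$ (see \cite{L95,LW}). We include the short argument for a general group.

\begin{prop}
Every factor of $[0,1]^G$ with more than one point has infinite entropy.
\end{prop}

\begin{proof}
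It suffices to show that $h(f)=\infty$ for every nonconstant continuous $f$. After an affine change, there are points $y$ and $z$ and a nonempty finite set $K\subset G$ such that $f<0$ at every point agreeing with $y$ on $K$, and $f>1$ at every point agreeing with $z$ on $K$.

Let $C\subset F_n$ be maximal such that the sets $Kc$, $c\in C$, are pairwise disjoint. Then $|C|\geq|F_n|/|K|^2$. For $t\in[0,1]^C$, define $x^t$ by $x^t_{gc}=(1-t_c)y_g+t_cz_g$ for $g\in K$ and $c\in C$, with all other coordinates zero. By the Poincar\'e--Miranda theorem, the image of $t\mapsto(f(cx^t))_{c\in C}$ contains $[0,1]^C$. Now (H2) gives $h(f)\geq|K|^{-2}\log(1/2s)$ for every $s\in(0,\frac12)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BMP} R. Bland, K. McGoff, and R. Pavlov, \emph{Subsystem entropies of shifts of finite type and sofic shifts on countable amenable groups}, arXiv:2201.01991.

\bibitem{desai} A. Desai, \emph{Subsystem entropy for $\Z^d$ sofic shifts}, Indag. Math. 17 (2006).

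\bibitem{DGL} T. Downarowicz, Y. Gutman, and C. Liu, \emph{Dynamical Cantor staircase functions and the small flow boundary property}, arXiv:2606.14337.

\bibitem{DL} A. Dranishnikov and M. Levin, \emph{A free $\Z$-action by isometries on a compact metric space which is not embeddable into a cubical shift}, arXiv:2508.14628.

\bibitem{G17} Y. Gutman, \emph{Embedding topological dynamical systems with periodic points in cubical shifts}, Ergodic Theory Dynam. Systems 37 (2017).

\bibitem{GLT} Y. Gutman, E. Lindenstrauss, and M. Tsukamoto, \emph{Mean dimension of $\Z^k$-actions}, Geom. Funct. Anal. 26 (2016).

\bibitem{GPW} Y. Gutman, G. Pessil, and X. Wang, \emph{Double variational principle for dynamical dimension}, arXiv:2612.03908.

\bibitem{KL} D. Kerr and H. Li, \emph{Ergodic Theory: Independence and Dichotomies}, Springer, 2016.

\bibitem{L95} E. Lindenstrauss, \emph{Lowering topological entropy}, J. Anal. Math. 67 (1995).

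\bibitem{L99} E. Lindenstrauss, \emph{Mean dimension, small entropy factors and an embedding theorem}, Publ. Math. IH\'ES 89 (1999).

\bibitem{LT} E. Lindenstrauss and M. Tsukamoto, \emph{Double variational principle for mean dimension}, Geom. Funct. Anal. 29 (2019).

\bibitem{LW} E. Lindenstrauss and B. Weiss, \emph{Mean topological dimension}, Israel J. Math. 115 (2000).

\bibitem{MP} K. McGoff and R. Pavlov, \emph{Ubiquity of entropies of intermediate factors}, arXiv:2005.05198.

\bibitem{M16} T. Meyerovitch, \emph{Positive sofic entropy implies finite stabilizer}, Entropy 18 (2016).

\bibitem{M26} T. Meyerovitch, \emph{A new notion of dimension for dynamical systems and shift embeddability}, arXiv:2601.13161.

\bibitem{OW} D. Ornstein and B. Weiss, \emph{Entropy and isomorphism theorems for actions of amenable groups}, J. Anal. Math. 48 (1987).

\bibitem{rudin} W. Rudin, \emph{Some theorems on Fourier coefficients}, Proc. Amer. Math. Soc. 10 (1959).

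\bibitem{SYC} T. Sauer, J. Yorke, and M. Casdagli, \emph{Embedology}, J. Stat. Phys. 65 (1991).

\bibitem{SW} M. Shub and B. Weiss, \emph{Can one always lower topological entropy?}, Ergodic Theory Dynam. Systems 11 (1991).

\bibitem{sidak} Z. \v Sid\'ak, \emph{Rectangular confidence regions for the means of multivariate normal distributions}, J. Amer. Statist. Assoc. 62 (1967).

\bibitem{TTY} M. Tsukamoto, M. Tsutaya, and M. Yoshinaga, \emph{$G$-index, topological dynamics and the marker property}, Israel J. Math. 251 (2022).

\bibitem{weiss} B. Weiss, \emph{Actions of amenable groups}, in Topics in Dynamics and Ergodic Theory, London Math. Soc. Lecture Note Ser. 310, 2003.

\end{thebibliography}

\end{document}
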